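\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CP}{\mathbb{CP}^{2}}

\begin{document}

\title{Exponentially many rigid gravitational instantons\\
in simply connected spacetime foam}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This article counts saddle points of the Euclidean gravitational action
that share one simply connected topology. For arbitrarily large Euler
number $\chi$, we construct at least $2^{4\chi/21-7}$ closed simply
connected Einstein four-manifolds which are homeomorphic to each other
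but pairwise non-isometric. They have the same negative cosmological
constant and the same action, and each is isolated and strictly stable.
They come from simply connected, infinitesimally rigid complex surfaces
of general type, whose existence answers a question of Bauer and
Catanese. Section 1 explains how the count enters Hawking's estimate of
the dominant topologies and describes earlier work. In section 2, a
complex surface is attached to a graph on the sphere. It is shown to be
simply connected in section 3 and rigid in section 4. In section 5, the
graphs are counted and the main result, Theorem \ref{thm:main}, is
proven. Section 6 deduces that the classical sum over these instantons
diverges at every fixed volume, and says what remains open.

\tableofcontents

\section{Why should one count gravitational instantons?}

\subsection{The multiplicity that is missing in Hawking's estimate}

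We use Planck units. By an instanton we mean a closed Riemannian
four-manifold with $R_{\mu\nu}=\Lambda g_{\mu\nu}$. If its volume is
$V$, its action is
\begin{equation}
I=-\frac{1}{16\pi}\int d^{4}x\sqrt{g}\,(R-2\Lambda)
=-\frac{\Lambda V}{8\pi}=c\sqrt{V},
\qquad c\equiv-\frac{\Lambda\sqrt{V}}{8\pi}.\label{eq:action}
\end{equation}
Hawking \cite{Hawking} argued that the path integral is dominated by
topologies with $\chi\approx hV$, where $h$ depends on a cutoff. Schulz
goes through this argument in section 3 of his review \cite{Schulz}, and
uses it in section 7 there to assess the proposed self-completeness of
gravity. Three assumptions enter the argument:
\begin{enumerate}
\item The relevant simply connected instantons of large $\chi$ have
$\Lambda<0$, and $c$ is of order $\sqrt{\chi}$.
\item The operators in their one loop determinants have positive
spectrum.
\item The number of instantons with a given topology can be neglected.
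\end{enumerate}
We construct a large family of instantons for which the first two
assumptions can be proven. The same family shows that the third one
drops a factor which is at least exponential in $\chi$. This is the
order of the factors that the estimate keeps.

\subsection{Earlier work}

Carlip \cite{Carlip} showed that the number of instantons with
$\Lambda<0$ grows at least factorially with $\Lambda^{2}V$. His examples
are coverings of a hyperbolic manifold, so the method needs a large
fundamental group and does not reach the simply connected foam of
\cite{Hawking,HPP}. For $\Lambda>0$, simply connected instantons of
unbounded Euler number were found very recently \cite{Ozuch,ChuStern},
as were infinitely many components of the Einstein moduli space of
$S^{4}$ \cite{Kerr}. There, $|c|$ is bounded by Bishop's volume
inequality, so these metrics are outside the regime of assumption 1.

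Simply connected instantons with $\Lambda<0$ are supplied by complex
surfaces with ample canonical class $K$. Arbitrarily many of them can be
homeomorphic, see e.g.\ \cite{BK}. The quantitative problem is to count
the connected components of the moduli space of surfaces of general type
with $K^{2}=y$. For regular surfaces, Catanese \cite{Catanese} proved
the upper bound $y^{77y^{2}}$. The best lower bound for simply connected
surfaces that we know of is Manetti's \cite{Manetti}, which is
$y^{\frac{1}{5}\log y}$ along a sequence of values of $y$. L\"onne and
Penegini \cite{LP} obtained a lower bound whose logarithm is roughly
$\sqrt{y}$, using regular surfaces with infinite fundamental group. Our
bound is
\[
2^{4y/31-7}\qquad\text{for }y=93p+58,\quad p\geq3,
\]
and it counts only simply connected surfaces that are isolated points of
the moduli space.

Assumption 2 requires the surface to be infinitesimally rigid, that is,
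$H^{1}(X,T_{X})=0$. Few rigid surfaces of general type are known, see
the lists in \cite{BC,SU}. Bauer and Catanese \cite[Question 1.5 A]{BC}
asked whether an infinitesimally rigid one can have a non-contractible
universal cover. Bauer and Pignatelli \cite{BP} constructed surfaces
which have such a cover and are rigid, but not infinitesimally rigid.
Frapporti and Gleissner \cite{FG} settled the question in dimension at
least three and record it as open for surfaces. Our surfaces answer it.
As far as we know, they are the first simply connected rigid surfaces of
general type.

Two ingredients are taken from elsewhere. Degtyarev \cite{Degtyarev}
used graphs on the sphere to produce exponentially many equisingular
families of trigonal and plane curves, and we use graphs in the same
way. Our fibres form the classical family of cyclic covers of degree six
and genus three that appears in Moonen's list \cite{Moonen}. Cyclic
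covers branched at four points also occur as fibres of the irregular
rigid surfaces in \cite{BC}.

\section{Complex surfaces from graphs on the sphere}

\subsection{Some definitions and known theorems}

Standard facts about complex surfaces are used as in \cite{BHPV}.
Throughout, $\chi$ is the topological Euler number and $\tau$ the
signature, so that $K^{2}=2\chi+3\tau$.

\begin{defn}
Graphs and instantons
\begin{itemize}
\item A graph $\Gamma$ is a finite connected graph embedded in the
oriented sphere. Loops and multiple edges are allowed.
\item The length of a face is its number of corners. Faces of length $1$
and $6$ are called monogons and hexagons. A vertex of valence $1$ is
called a leaf.
\item We write $v_{k}$ for the number of vertices of valence $k$, and
$f_{k}$ for the number of faces of length $k$.
\item A graph is admissible if the following conditions hold.
\begin{itemize}
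\item[(a)] It has $6\nu$ edges for an integer $\nu$, and every valence
and every face length is $1$ or $6$.
\item[(b)] $f_{6}>v_{6}$ and $f_{1}\geq18$.
\item[(c)] Some hexagon has leaves at two corners that are two steps
apart, and some hexagon has leaves at two corners that are three steps
apart.
\end{itemize}
\item An instanton is strictly stable if the operator
\[
(\Delta_{E}h)_{\mu\nu}=-\nabla^{\rho}\nabla_{\rho}h_{\mu\nu}
-2R_{\mu\rho\nu\sigma}h^{\rho\sigma}
\]
is positive definite on transverse traceless symmetric tensors.
\item An instanton is isolated if it is an isolated point in the space
of Einstein metrics on its manifold, modulo diffeomorphisms and scaling.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:numbers}
An admissible graph satisfies
\begin{equation}
6v_{6}+v_{1}=6f_{6}+f_{1}=12\nu,\qquad
v_{1}+v_{6}+f_{1}+f_{6}=6\nu+2,\label{eq:euler}
\end{equation}
\begin{equation}
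5(v_{6}+f_{6})=18\nu-2,\qquad5f_{6}>9\nu,\qquad\nu>15.\label{eq:numbers}
\end{equation}
\end{lem}
\begin{proof}
The valences and the face lengths each add up to twice the number of
edges. Together with Euler's formula, this is (\ref{eq:euler}).
Eliminating $v_{1}$ and $f_{1}$ gives the equation in
(\ref{eq:numbers}). By (b), $10f_{6}\geq5(v_{6}+f_{6})+5>18\nu$, and
therefore $18\leq f_{1}=12\nu-6f_{6}<6\nu/5$.
\end{proof}

\begin{thm}[Riemann existence theorem]\label{thm:riemann}
For a graph $\Gamma$ with $k\geq1$ edges, there is a rational function
$t:\PP^{1}\to\PP^{1}$ of degree $2k$, unramified outside $0,1,\infty$,
such that $\Gamma=t^{-1}([1,\infty])$ up to an orientation preserving
homeomorphism. It has one double pole on each edge. The function $t-1$
vanishes at each vertex to an order equal to the valence. Each face
contains one zero of $t$, called its centre, whose order is the length
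of the face.
\end{thm}
\begin{proof}
See \cite[chapters 1 and 2]{LZ}.
\end{proof}

\begin{thm}[Aubin, Yau, Koiso]\label{thm:KE}
Let $X$ be a smooth projective surface with ample $K_{X}$, and let
$\Lambda<0$. Then $X$ has a unique K\"ahler metric with
$R_{\mu\nu}=\Lambda g_{\mu\nu}$, and for this metric
\begin{equation}
V=\frac{2\pi^{2}K_{X}^{2}}{\Lambda^{2}},\qquad
I=\frac{\pi K_{X}^{2}}{4|\Lambda|},\qquad
c^{2}=\frac{K_{X}^{2}}{32}.\label{eq:KE}
\end{equation}
If $H^{1}(X,T_{X})=0$, then $\Delta_{E}$ is positive definite on all
symmetric tensors, and the metric is strictly stable and isolated.
\end{thm}
\begin{proof}
Existence and uniqueness are shown in \cite{Aubin,Yau}. The K\"ahler
class is $2\pi c_{1}(X)/\Lambda$, which gives $V$, and then
(\ref{eq:action}) gives $I$ and $c$.

By \cite{Koiso} and \cite[chapter 12]{Besse}, see also \cite{DWW}, the
operator $\Delta_{E}$ preserves the Hermitian and the anti-Hermitian
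tensors. The former are identified with real $(1,1)$-forms, and on them
$\Delta_{E}$ is the Hodge Laplacian minus $2\Lambda$. The latter embed
into the $(0,1)$-forms with values in $T_{X}$, and on them $\Delta_{E}$
is a positive multiple of the Dolbeault Laplacian, whose kernel is
$H^{1}(X,T_{X})$. This gives positivity. An Einstein metric for which
$\Delta_{E}$ has no transverse traceless kernel is isolated
\cite[chapter 12]{Besse}.
\end{proof}

\begin{thm}[Freedman]\label{thm:freedman}
A closed simply connected smooth four-manifold whose intersection form
is odd and indefinite of type $(b_{+},b_{-})$ is homeomorphic to
$b_{+}\CP\#b_{-}\overline{\CP}$.
\end{thm}
\begin{proof}
An odd indefinite unimodular form is diagonalizable over $\ZZ$, so this
follows from \cite[Theorem 1.5]{Freedman}.
\end{proof}

\subsection{The construction of the surface and its invariants}
\label{sec:construction}

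Let $\Gamma$ be admissible, with function $t$ from Theorem
\ref{thm:riemann}. We write $t=C/A^{2}$ with coprime binary forms $A,C$
of degrees $6\nu,12\nu$, and we define $B$ by
\[
C=A^{2}-4B.
\]
The forms $A,B,C$ are pairwise coprime. The zeros of $B$ are the
vertices, the zeros of $C$ are the face centres, and all these zeros
have order $1$ or $6$.

Let $w,z$ be the fibre coordinates on the total space of
$\OO(3\nu)\oplus\OO(4\nu)$ over $\PP^{1}$. We consider the surface
\begin{equation}
z^{3}=w^{4}+Aw^{2}+B\label{eq:surface}
\end{equation}
and its closure $X'$, given by $uz^{3}=w^{4}+Aw^{2}u^{2}+Bu^{4}$, in the
$\PP^{2}$-bundle that compactifies this total space. The fibres of
$X'\to\PP^{1}$ are irreducible plane quartics. Each meets the line $u=0$
in a single smooth point, with multiplicity four. These points form a
section $\sigma$.

A fibre is singular only if $BC=0$. Over a vertex it has one singular
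point, at $w=z=0$, and there we put $y=w\sqrt{A+w^{2}}$. Over a face
centre it has two, at $w^{2}=-A/2$, $z=0$, and there we put
$y=w^{2}+A/2$. Equation (\ref{eq:surface}) becomes $z^{3}=y^{2}+B$ or
$z^{3}=y^{2}-C/4$. With a suitable local coordinate $x$ on the base,
there are thus two local forms.
\begin{itemize}
\item Over a leaf or the centre of a monogon, $z^{3}=y^{2}+x$. Here $X'$
is smooth with coordinates $y,z$, and the fibre has a cusp.
\item Over a vertex of valence $6$ or the centre of a hexagon,
$z^{3}=y^{2}+x^{6}$. This is a simple elliptic singularity of $X'$.
\end{itemize}
So $X'$ is normal and has
\[
n\equiv v_{6}+2f_{6}
\]
singular points. Let $X=X_{\Gamma}$ be its minimal resolution, and let
$\varphi:X\to\PP^{1}$ be the resulting fibration of genus three.

Each singular point is resolved by the blow-up with weights $1,3,2$ for
$x,y,z$. In the chart $y=x^{3}y_{1}$, $z=x^{2}z_{1}$, the surface is
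$z_{1}^{3}=y_{1}^{2}+1$. The exceptional curve $E$ is therefore a smooth
elliptic curve, and $\varphi$ is a submersion in this chart. The chart
misses one point of $E$, near which there are coordinates $r,s$ with
\begin{equation}
x=rs,\qquad y=s^{3},\qquad z=s^{2}(1+r^{6})^{1/3}.\label{eq:chart}
\end{equation}
Here $E=\{s=0\}$, and the strict transform $F'$ of the fibre is
$\{r=0\}$. Hence all fibres of $\varphi$ are reduced, $E$ meets $F'$ in
one node, and $E^{2}=-1$.

Away from $\sigma$, the relative dualizing sheaf of $X'$ is generated by
\[
\eta=dw/z^{2},
\]
and $\eta$ vanishes to order four along $\sigma$. Since the fibres are
plane quartics, the direct image of the $\ell$-th power of this sheaf
is, for $\ell=1,2$,
\begin{equation}
\bigoplus_{i+j\leq\ell}\OO\big((5\ell-3i-4j)\nu\big)\cdot
w^{i}z^{j}\eta^{\ell}.\label{eq:monomials}
\end{equation}
By (\ref{eq:chart}), the form $dx\wedge dy/z^{2}$ is a unit times
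$dr\wedge ds/s$. So $\eta$ has a simple pole along each $E$. With $F$
the class of a fibre, we get
\begin{equation}
K_{X}\sim4\sigma+(5\nu-2)F-\sum E.\label{eq:K}
\end{equation}

\begin{prop}\label{prop:invariants}
The class $K_{X}$ is ample, the intersection form of $X$ is odd, and
\[
K_{X}^{2}=24\nu-16-n>32,\qquad\chi=72\nu-8-11n.
\]
\end{prop}
\begin{proof}
The form is odd because $E^{2}=-1$. The curves $E$ are disjoint from
$\sigma$ and from each other. Adjunction and (\ref{eq:K}) give
$\sigma^{2}=-\nu$, and then
$K_{X}^{2}=-16\nu+8(5\nu-2)-n$. This exceeds $32$, since $n\leq6\nu$ and
$\nu>15$.

The Euler number is $2\cdot(-4)$ plus the sum of the Milnor numbers of
the critical points of $\varphi$. There are $n$ nodes and
$v_{1}+2f_{1}=36\nu-6n$ cusps, so $\chi=-8+n+2(36\nu-6n)$.

We have $K_{X}\cdot\sigma=\nu-2$, $K_{X}\cdot F=4$, $K_{X}\cdot E=1$ and
$K_{X}\cdot F'\in\{2,3\}$. There are $v_{6}+f_{6}$ reducible fibres, so
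(\ref{eq:K}) and (\ref{eq:numbers}) give
\[
K_{X}\sim4\sigma+\sum F'+\frac{7\nu-8}{5}F.
\]
Thus $K_{X}$ is also positive on every irreducible curve other than
$\sigma$ that is not contained in a fibre. By the Nakai--Moishezon
criterion it is ample.
\end{proof}

Let $\zeta=e^{2\pi i/3}$. The automorphisms $\iota:w\mapsto-w$ and
$z\mapsto\zeta z$ of $X'$ lift to $X$ and generate a cyclic group $G$ of
order six, which preserves every fibre.

\section{The fundamental group of the surface}

On a smooth fibre, the quotient by $z\mapsto\zeta z$ is a sphere. So this
automorphism makes the first homology of the fibre a module over
$\ZZ[\zeta]$. Where $A\neq0$, we can locally rescale $w$ and $z$ so that
$A=-2$. The fibre then becomes
\[
F_{t}:\quad z^{3}=(w^{2}-1)^{2}-t.
\]

\begin{lem}\label{lem:cycles}
For $0<t<1$, the $\ZZ[\zeta]$-module $H_{1}(F_{t},\ZZ)$ has a basis
$e_{-},e_{0},e_{+}$, depending continuously on $t$, with the following
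properties.
\begin{enumerate}
\item The cycles $e_{\pm}$ shrink to the cusps of $F_{0}$ as $t\to0$,
and $e_{0}$ shrinks to the cusp of $F_{1}$ as $t\to1$.
\item The submodule on which $\iota=-1$ is spanned by $e_{0}$ and
$e\equiv e_{+}-e_{-}$.
\item There is a unit $\varepsilon\in\ZZ[\zeta]$ such that the monodromy
$\mu$ around $t=0$ satisfies
\[
\mu^{2}e_{0}=e_{0}+\varepsilon(1-\zeta)e,\qquad
\mu^{3}e_{0}=e_{0}-2\varepsilon\zeta e.
\]
\end{enumerate}
\end{lem}
\begin{proof}
The finite branch points $w=\pm\sqrt{1\pm\sqrt{t}}$ are real and bound
three consecutive segments. Each segment has three lifts with common
ends. The difference of two lifts generates the first homology of their
union freely over $\ZZ[\zeta]$. We call these generators
$e_{-},e_{0},e_{+}$, from left to right, and we choose
$e_{-}=\iota e_{+}$. The curve $F_{t}$ without its single point at
infinity retracts onto the preimage of the three segments, so they form
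a basis. The outer segments shrink as $t\to0$ and the middle one as
$t\to1$, which proves 1.

The involution $\iota$ fixes the three points over $w=0$, so it reverses
each lift of the middle segment. Hence $\iota e_{0}=-e_{0}$, which
proves 2.

When $t$ runs through a small circle around $0$, the two branch points
near $1$ are exchanged by a half turn, and so are the two near $-1$. The
points over $w=0$ return to themselves. A lift of the middle segment is
therefore carried to a path homotopic to the same lift, prolonged at
each end by a lift of the adjacent segment. This gives
$\mu e_{0}=e_{0}+\varepsilon e_{+}+\varepsilon'e_{-}$ with units
$\varepsilon,\varepsilon'$. Since $\mu$ commutes with $\iota$, we have
$\varepsilon'=-\varepsilon$.

Near each cusp of $F_{0}$ the family is $z^{3}=y^{2}-t$, with monodromy
$(y,z)\mapsto(-y,\zeta z)$. Hence $\mu e_{\pm}=-\zeta e_{\pm}$. Now 3
follows from $\mu e_{0}=e_{0}+\varepsilon e$ and
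$1-\zeta+\zeta^{2}=-2\zeta$.
\end{proof}

\begin{thm}\label{thm:pi1}
For every admissible graph, $X$ is simply connected.
\end{thm}
\begin{proof}
The complement of the singular fibres is a fibre bundle with the section
$\sigma$. Its fundamental group is generated by loops in one fibre and
loops in $\sigma$, and it maps onto $\pi_{1}(X)$. As $\sigma$ is a
sphere in $X$, the fundamental group of any smooth fibre maps onto
$\pi_{1}(X)$.

By (b), there is a monogon. The fibre over its centre is an irreducible
quartic with two cusps, so it is homeomorphic to a torus. It has a
neighbourhood that deformation retracts onto it and contains smooth
fibres. Hence $\pi_{1}(X)$ is abelian, and it suffices to show that
$H\equiv H_{1}(X,\ZZ)$ vanishes.

For a smooth fibre $F$, the kernel of $H_{1}(F,\ZZ)\to H$ is a
$\ZZ[\zeta]$-submodule, because $G$ acts on $X$. Let $H^{-}\subset H$ be
the image of the submodule on which $\iota=-1$. Parallel transport
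commutes with $G$ and does not change images in $H$. So $H^{-}$ does not
depend on the fibre.

The set $t^{-1}((0,1))$ consists of arcs, which we call spokes, that
join the centre of each face to its corners. On an open face, $A$ has no
zero and thus has a sixth root. There the smooth fibres form the
pull-back of the family $F_{t}$, and passing from one spoke to the next
acts by $\mu$. If a spoke ends at a leaf, the cycle $e_{0}$ over it
shrinks to a point of $X$ and maps to zero in $H$.

Suppose that a hexagon has leaves at two corners $j$ steps apart. Over
the second of the two spokes, both $e_{0}$ and $\mu^{j}e_{0}$ then map
to zero. For $j=2$, Lemma \ref{lem:cycles} and
$(1-\zeta)(1-\zeta^{2})=3$ give $3H^{-}=0$. For $j=3$, the lemma gives
$2H^{-}=0$. By (c) both cases occur, so $H^{-}=0$.

Finally, take a fibre over the spoke of a monogon. The cycles $e_{\pm}$
shrink to points of $X$, and $e_{0}$ maps into $H^{-}=0$. The homology
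of this fibre maps onto $H$, so $H=0$.
\end{proof}

\section{The rigidity of the surface}

\subsection{Two direct images}

Let $\omega=K_{X}\otimes\varphi^{*}\OO(2)$ be the relative canonical
bundle. Let $Z$ be the critical scheme of $\varphi$, and let
$\mathcal{I}$ be its ideal, generated by the partial derivatives of
$\varphi$. At a cusp, $\mathcal{I}=(y,z^{2})$, and this ideal contains
$x$. At a node, $\mathcal{I}=(r,s)$. We put
\[
\mathcal{V}=\varphi_{*}\omega,\qquad
\mathcal{Q}=\varphi_{*}(\mathcal{I}\otimes\omega^{2}).
\]
Since $X'$ is normal, these are subsheaves of (\ref{eq:monomials}) for
$\ell=1$ and $\ell=2$. They are invariant under $G$, so they are the
direct sums of their eigensheaves. For fixed $\ell$, the monomials in
(\ref{eq:monomials}) belong to different characters of $G$, except that
$\eta^{2}$ and $w^{2}\eta^{2}$ belong to the same one.

\begin{lem}\label{lem:V}
The summands of $\mathcal{V}$ belonging to $\eta$, $w\eta$ and $z\eta$
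have degrees
\[
\frac{7\nu+2}{5},\qquad\frac{f_{1}}{6},\qquad\nu.
\]
All three are at least $3$, and the first is strictly the largest.
\end{lem}
\begin{proof}
A form $g\eta$ is regular on $X$ if and only if $g$ vanishes at the
singular points of $X'$. The function $z$ vanishes at all of them, and
$w$ vanishes exactly at those over vertices. The degrees are therefore
$5\nu-v_{6}-f_{6}$, $2\nu-f_{6}$ and $\nu$. Lemma \ref{lem:numbers} and
(b) give the stated values and $3\leq f_{1}/6<\nu/5$.
\end{proof}

\begin{lem}\label{lem:Q}
We have $\mathcal{Q}=\OO(-2)\oplus\mathcal{Q}'$, where $\mathcal{Q}'$ is
a successive extension of line bundles of positive degree. Furthermore,
$R^{1}\varphi_{*}(\mathcal{I}\otimes\omega^{2})=0$.
\end{lem}
\begin{proof}
Near a cusp, $g\eta^{2}$ lies in $\mathcal{I}\otimes\omega^{2}$ if and
only if $g\in(y,z^{2})$. Near a curve $E$, the condition is that $g$
vanishes to order two along $E$ and that $g/s^{2}$ vanishes at the node.
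For a function $k(x)$ on the base, the chart (\ref{eq:chart}) gives the
following rules.
\begin{itemize}
\item If $g$ is divisible by $y$ or by $z^{2}$, there is no condition.
\item If $g$ is $k(x)z$ times a unit, the condition is $k(0)=0$ in both
cases.
\item If $g$ is $k(x)$ times a unit, then $k$ must vanish to order one
at a cusp, and to order two at a curve $E$.
\end{itemize}
At the critical points over a vertex, $w$ is $y$ times a unit. At those
over a face centre, $w$ is a unit. The table lists the resulting orders
to which the coefficient of each monomial must vanish. The last column
is the degree of the line bundle so defined, computed with
(\ref{eq:euler}) and (\ref{eq:numbers}).
\begin{center}
\begin{tabular}{c|c|cccc|c}
 & degree in (\ref{eq:monomials}) & leaf & valence $6$ & monogon &
hexagon & degree in $\mathcal{Q}$\\
\hline
$\eta^{2}$ & $10\nu$ & 1 & 2 & 1 & 2 & $(2\nu-8)/5$\\
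$w\eta^{2}$ & $7\nu$ & 0 & 0 & 1 & 2 & $4f_{6}-5\nu$\\
$z\eta^{2}$ & $6\nu$ & 1 & 1 & 1 & 1 & $-2$\\
$wz\eta^{2}$ & $3\nu$ & 0 & 0 & 1 & 1 & $5f_{6}-9\nu$\\
$z^{2}\eta^{2}$ & $2\nu$ & 0 & 0 & 0 & 0 & $2\nu$
\end{tabular}
\end{center}
By (\ref{eq:numbers}), every degree in the last column other than $-2$
is positive. The last four rows are eigensheaves of $\mathcal{Q}$.

The remaining eigensheaf has rank two. It maps to $\OO(4\nu)$ by
$(k_{0}+k_{1}w^{2})\eta^{2}\mapsto k_{1}$, and the kernel is the line
bundle in the first row. The map is onto: by the first rule,
$w^{2}\eta^{2}$ is a local section near each vertex, and
$(w^{2}+A/2)\eta^{2}$ is one near each face centre. This proves the
first claim.

The bundle $\omega$ has positive degree on every component of every
fibre, and the fibres are reduced. By duality on the fibres,
$R^{1}\varphi_{*}\omega^{2}=0$. It remains to show that
$\varphi_{*}\omega^{2}\to\varphi_{*}(\omega^{2}|_{Z})$ is onto. At a
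cusp, $\omega^{2}|_{Z}$ has the basis $\eta^{2},z\eta^{2}$. At a node,
it is generated by $z\eta^{2}$, which is regular along the whole fibre.
If a fibre has two critical points, $w$ takes different values at them,
and the products of these sections with $1$ and $w$ span the sum of the
two spaces.
\end{proof}

\subsection{The vanishing of infinitesimal deformations}

\begin{thm}\label{thm:rigid}
For every admissible graph, $H^{1}(X,T_{X})=0$.
\end{thm}
\begin{proof}
The differential of $\varphi$ has isolated zeros. Its Koszul complex is
therefore an exact sequence
\[
0\to\varphi^{*}\OO(-2)\to\Omega_{X}^{1}\to\mathcal{I}\otimes\omega\to0.
\]
We write $(k)$ for the twist by $\varphi^{*}\OO(k)$ and tensor with
$K_{X}=\omega(-2)$:
\begin{equation}
0\to\omega(-4)\to\Omega_{X}^{1}\otimes K_{X}\to
\mathcal{I}\otimes\omega^{2}(-2)\to0.\label{eq:sequence}
\end{equation}
We have $R^{1}\varphi_{*}\omega=\OO$. The Leray spectral sequence and
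Lemmas \ref{lem:V} and \ref{lem:Q} give
\begin{align*}
h^{1}(X,\omega(-4)) & =h^{1}(\PP^{1},\mathcal{V}(-4))
+h^{0}(\PP^{1},\OO(-4))=0,\\
h^{2}(X,\omega(-4)) & =h^{1}(\PP^{1},\OO(-4))=3,\\
h^{1}(X,\mathcal{I}\otimes\omega^{2}(-2)) &
=h^{1}(\PP^{1},\OO(-4))+h^{1}(\PP^{1},\mathcal{Q}'(-2))=3.
\end{align*}
A surface of general type has no nonzero holomorphic vector field. So
$H^{2}(X,\Omega_{X}^{1}\otimes K_{X})=H^{0}(X,T_{X})^{*}=0$, and the
cohomology sequence of (\ref{eq:sequence}) contains
\[
0\to H^{1}(X,\Omega_{X}^{1}\otimes K_{X})\to\mathbb{C}^{3}\to
\mathbb{C}^{3}\to0.
\]
The first term must vanish, and it is the Serre dual of
$H^{1}(X,T_{X})$.
\end{proof}

As a check, the lemmas give $\deg\mathcal{V}=8\nu-n$ and
$\deg\mathcal{Q}=9n-40\nu$. By (\ref{eq:sequence}), the holomorphic
Euler characteristic of $T_{X}$ is then $8n-32\nu-12$. This agrees with
the Riemann--Roch value $(7K_{X}^{2}-5\chi)/6$ from Proposition
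\ref{prop:invariants}.

\section{The number of instantons with a given topology}

\subsection{The metric determines the graph}

\begin{prop}\label{prop:recover}
Let $\Gamma,\tilde{\Gamma}$ be admissible graphs.
\begin{enumerate}
\item If $X_{\Gamma}$ is isomorphic to $X_{\tilde{\Gamma}}$ or to its
complex conjugate, then a homeomorphism of the sphere carries $\Gamma$
to $\tilde{\Gamma}$.
\item If the two surfaces have the same nonzero signature, then every
isometry between their K\"ahler--Einstein metrics is holomorphic or
antiholomorphic.
\end{enumerate}
\end{prop}
\begin{proof}
1. The conjugate surface belongs to the mirror image of the graph, so it
suffices to consider an isomorphism. Suppose that $X_{\Gamma}$ had two
different fibrations with connected fibres $F,\tilde{F}$ of genus three.
Then $F\cdot\tilde{F}\geq1$, and the Hodge index theorem would give
\[
2K_{X}^{2}\leq K_{X}^{2}\,(F+\tilde{F})^{2}\leq
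\big(K_{X}\cdot(F+\tilde{F})\big)^{2}=64,
\]
contrary to Proposition \ref{prop:invariants}. Hence the isomorphism
covers a M\"obius transformation of the base.

It preserves the summand of largest degree in $\mathcal{V}$. By Lemma
\ref{lem:V} this summand is spanned by $\eta$, whose only zero on a
smooth fibre lies on $\sigma$. So the isomorphism preserves $\sigma$. On
a smooth fibre, the functions whose only pole is at $\sigma$ and has
order at most three are spanned by $1$ and $w$. Thus
$\tilde{w}=\alpha w+\beta$ on each smooth fibre. The four finite branch
points add up to zero on both sides, so $\beta=0$,
$\tilde{A}=\alpha^{2}A$ and $\tilde{B}=\alpha^{4}B$. The M\"obius
transformation therefore carries $t=1-4B/A^{2}$ to $\tilde{t}$, and
$\Gamma$ to $\tilde{\Gamma}$.

2. Because of the signatures, the isometry preserves orientation. It
pulls the second K\"ahler form back to a parallel self-dual two-form.
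The bundle of self-dual forms is the parallel sum of the line spanned by
the first K\"ahler form and the real bundle underlying $K_{X}$. The
latter has no nonzero parallel section, as $c_{1}(X)\neq0$. So the two
K\"ahler forms, and hence the two complex structures, agree up to sign.
\end{proof}

\subsection{A large family of admissible graphs}

We use two operations in a corner of a face. Attaching a leaf by a new
edge raises the valence of the vertex by $1$ and the length of the face
by $2$. Attaching a petal, by which we mean a small loop bounding a new
monogon, raises the valence by $2$ and the length of the old face by
$1$.

Let $p\geq3$ and $q\geq1$ be integers, and put $m=3p+2q-1$. We view the
sphere without its poles as a cylinder, and we fix a line along the
cylinder, called the axis. On the axis we place vertices
$P_{1},\ldots,P_{3m}$ in this order. At each $P_{i}$ we draw a loop
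around the cylinder, called a ring. Gap $i$ is the annulus between rings
$i$ and $i+1$. The graph is completed as follows.
\begin{itemize}
\item In each of the $2m$ gaps with $i\not\equiv0\pmod3$, we join
$P_{i}$ to $P_{i+1}$ along the axis. Inside the gap, we attach a leaf to
that one of the two vertices whose index is $2$ modulo $3$. The leaf may
lie on either side of the axis.
\item Of the other $m-1$ gaps, we choose $3p-1$ to be of type I. There
we join $P_{i}$ to $P_{i+1}$ along the axis and attach a petal to each
of them inside the gap. Each petal may lie on either side of the axis.
\item The remaining $2q-1$ gaps are of type II. There we place a new
vertex on the axis and join it to each of $P_{i},P_{i+1}$ by two edges
bounding a thin digon. We attach a leaf in each of the four corners of
the two digons.
\item In each of the two polar discs we place a new vertex $U$ and join
it to the adjacent ring vertex by two edges bounding a thin digon.
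Inside the digon we attach two leaves to $U$. In the rest of the disc we
attach a petal to $U$ and, on a fixed side of the axis, a leaf to the
ring vertex.
\end{itemize}

\begin{lem}\label{lem:graphs}
All these graphs are admissible, with
\[
\nu=5p+5q-1,\qquad n=27p+28q-6.
\]
Up to homeomorphisms of the sphere, their number is at least
\begin{equation}
N_{p,q}\equiv\binom{3p+2q-2}{2q-1}\,2^{12p+4q-6}.\label{eq:N}
\end{equation}
\end{lem}
\begin{proof}
A vertex $P_{i}$ with $i\equiv2\pmod3$ carries a ring, two axis edges
and two leaves. Any other $P_{i}$ receives valence $2$ from its ring,
$1$ from a gap of the first kind, and $3$ from its other side. The new
vertices have valence $4+2$ in a gap of type II and $2+2+2$ in a polar
disc. So all vertices other than the leaves have valence $6$.

A gap cut along one axis edge is a face of length $4$, and it receives
one leaf or two petals. Every digon receives two leaves. The remaining
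face in a gap of type II has length $6$. The remaining face in a polar
disc has length $3$ and receives a leaf and a petal. So all faces other
than the monogons are hexagons. Counting gives
\begin{align*}
v_{6} & =3m+(2q-1)+2=9p+8q-2,\\
f_{6} & =2m+(3p-1)+3(2q-1)+4=9p+10q-2,\\
f_{1} & =2(3p-1)+2=6p.
\end{align*}
The number of edges is $(6f_{6}+f_{1})/2=6(5p+5q-1)$. This proves (a),
(b) and the values of $\nu$ and $n$. The leaves in a polar digon are two
steps apart, and those in a digon of type II are three steps apart. This
proves (c).

The construction involves $\binom{m-1}{2q-1}2^{2m}4^{3p-1}=4N_{p,q}$
choices. The rings are exactly the loops that do not bound a monogon. A
homeomorphism between two of our graphs therefore preserves or reverses
the order of the rings, and it preserves or reverses the orientation. If
it preserves both, it preserves the type of each gap and the cyclic
order of the edges at each $P_{i}$, so all the choices agree. Hence at
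most four choices lead to the same graph up to homeomorphism.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
For integers $p\geq3$ and $q\geq1$, let
\[
M_{p,q}=(26p+24q-9)\,\CP\;\#\;(37p+28q-7)\,\overline{\CP},
\]
so that $\chi=63p+52q-14$ and $\tau=-11p-4q-2$. There are at least
$N_{p,q}$ smooth projective surfaces $X$, with $N_{p,q}$ as in
(\ref{eq:N}), that have the following properties.
\begin{enumerate}
\item Each is homeomorphic to $M_{p,q}$, and in particular simply
connected.
\item Each has ample $K_{X}$, $K_{X}^{2}=93p+92q-34$ and
$H^{1}(X,T_{X})=0$. No two are isomorphic or complex conjugate, and each
is a connected component of the moduli space of surfaces of general
type.
\item For every $\Lambda<0$, their K\"ahler--Einstein metrics are
pairwise non-isometric, isolated and strictly stable. They all have the
volume and action (\ref{eq:KE}), and $\chi/32<c^{2}<\chi/16$.
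\end{enumerate}
One always has $N_{p,q}\geq2^{\chi/13}$. For $q=1$ one has
\[
N_{p,1}\geq2^{4\chi/21-7}\qquad\text{and}\qquad
N_{p,1}\geq2^{4K_{X}^{2}/31-7}.
\]
\end{thm}
\begin{proof}
We take the surfaces $X_{\Gamma}$ of $N_{p,q}$ inequivalent graphs from
Lemma \ref{lem:graphs}. Proposition \ref{prop:invariants} gives
ampleness and the values of $\chi$ and $K_{X}^{2}$, and then
$\tau=(K_{X}^{2}-2\chi)/3$. The surfaces are simply connected by Theorem
\ref{thm:pi1}. Their intersection form is odd, with
$b_{\pm}=(\chi-2\pm\tau)/2$, so Theorem \ref{thm:freedman} gives 1.

By Theorem \ref{thm:rigid}, $H^{1}(X,T_{X})=0$. As $X$ is its own
canonical model, it is an isolated point of the moduli space. Together
with Proposition \ref{prop:recover}, this gives 2. Statement 3 follows
from Theorem \ref{thm:KE}, Proposition \ref{prop:recover} and
$\chi<K_{X}^{2}<2\chi$.

Finally, $13(12p+4q-6)-\chi=93p-64>0$. For $q=1$ we have
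$N_{p,1}=3p\,2^{12p-2}\geq2^{12p+1}$, $\chi=63p+38$ and
$K_{X}^{2}=93p+58$, which gives the last two bounds.
\end{proof}

The smallest case, $p=3$ and $q=1$, has $\chi=227$ and $K_{X}^{2}=337$,
and yields at least $9\cdot2^{34}$ instantons. A closed simply connected
four-manifold is its own universal cover and is not contractible. So
each of these surfaces answers Question 1.5 A of \cite{BC} in the
affirmative.

\section{A comment on the sum over topologies}

The instantons of Theorem \ref{thm:main} satisfy assumption 1 of section
1. They also satisfy assumption 2. Indeed, $\Delta_{E}$ is positive on
the trace and traceless parts, and the ghost operator
$-\nabla^{\rho}\nabla_{\rho}-\Lambda$ is positive because $\Lambda<0$.
After the usual rotation of the conformal factor \cite{GHP}, the one
loop integral thus has no zero modes and no negative modes. In
particular, these saddle points do not belong to a continuous family
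that a single term of the sum could account for.

At fixed $\Lambda$, the classical weight of an instanton is $e^{-I}$. At
fixed volume, $\Lambda$ is a Lagrange multiplier, and the weight is
$e^{-I+\Lambda V/8\pi}=e^{-2c\sqrt{V}}$.

\begin{cor}\label{cor:sum}
Let the following sums run over the isometry classes of simply
connected, isolated, strictly stable instantons of negative scalar
curvature.
\begin{enumerate}
\item For every $V>0$, the sum of $e^{-2c\sqrt{V}}$ over those of volume
$V$ diverges.
\item For every $\Lambda\leq-31\pi/(16\ln2)\approx-8.78$, the sum of
$e^{-I}$ over those with cosmological constant $\Lambda$ diverges.
\end{enumerate}
\end{cor}
\begin{proof}
We keep only the instantons on $M_{p,1}$, scaled to the given volume or
cosmological constant. By (\ref{eq:KE}), their contributions to the two
sums are at least
\[
3p\,2^{12p-2}\exp\Big(-\sqrt{(93p+58)V/8}\,\Big)\qquad\text{and}\qquad
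3p\,2^{12p-2}\exp\Big(-\frac{\pi(93p+58)}{4|\Lambda|}\Big).
\]
The first tends to infinity with $p$. So does the second, provided that
$12\ln2\geq93\pi/(4|\Lambda|)$.
\end{proof}

The multiplicity is what causes this divergence. By Noether's
inequality, simply connected surfaces with ample $K$ and $K^{2}=y$ have
only $O(y)$ homeomorphism types. If each type is counted once, both sums
over K\"ahler--Einstein surfaces converge for all $V>0$ and $\Lambda<0$.
They would still converge with a multiplicity $y^{\frac{1}{5}\log y}$.

Hawking, Page and Pope \cite{HPP} represent each topology by a connected
sum of standard building blocks. Schulz \cite[section 7.1]{Schulz}
cautions that this reproduces the topology but not the metric. Theorem
\ref{thm:main} makes the caution quantitative: one sum of copies of
$\CP$ and $\overline{\CP}$ stands for exponentially many distinct saddle
points of equal action.

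Corollary \ref{cor:sum} concerns the classical weights only. We have not
estimated the one loop determinants, and the terms that cause the
divergence have Planckian or larger curvature, where loop corrections
are not small. So we neither prove nor disprove $\chi\approx hV$ for the
full path integral. At the formal level of Hawking's calculation, a
multiplicity $e^{\kappa\chi}$ would combine with his one loop factor
$(\Lambda/\Lambda_{0})^{-a\chi}$ and replace the cutoff $\Lambda_{0}$ by
$e^{\kappa/a}\Lambda_{0}$. It would thus change $h$, which no
subexponential multiplicity does.

Three mathematical questions remain open. We do not know how many
diffeomorphism types occur among the surfaces on $M_{p,q}$. Our
manifolds are not spin, and we do not know whether the theorem has a
spin analogue. Finally, we have no exponential upper bound for the
number of all simply connected instantons with $\Lambda<0$ and given
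$\chi$, counted up to deformation.

\end{document}
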